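# Polylogarithmic Collective Exploration of Arbitrary Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A team of $k$ communicating agents must explore an unknown graph as fast as possible. Depth-first search by one agent is $O(k)$-competitive. It has been open whether any algorithm is $o(k)$-competitive on arbitrary graphs. We give a deterministic $O(\log^2 k)$-competitive algorithm, matching the best ratio known for trees. The proof is a reduction to asynchronous tree exploration. It builds on the subtree-splitting idea that Bampas, Chalopin, Das, Hackfeld and Karousatou introduced for energy-constrained agents.

## 1. Introduction

A team of $k\ge2$ agents starts at a vertex $r$ of an unknown finite, connected, undirected graph $G$. The graph has $n\ge2$ vertices and $m$ edges, and $D$ is the largest distance from $r$. In each round, every agent crosses one edge or stays put. Vertices have distinct identifiers. Communication and computation are unrestricted. We treat both standard versions of the problem.

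* In the **vertex model**, an agent sees the identifiers of the neighbours of its current vertex. Every vertex must be visited.
* In the **edge model**, an agent sees only the identifier of its current vertex, the numbered ports there, and the port by which it entered. Every edge must be traversed.

Even with a map, the team needs at least $\max\{D,(n-1)/k\}$ rounds in the vertex model and $\max\{D,m/k\}$ rounds in the edge model. An algorithm is *$c(k)$-competitive* if, on every graph, it takes at most $c(k)$ times as long as an optimal team with a map.

### Previous results

For **trees**, Fraigniaud, Gąsieniec, Kowalski and Pelc [13] obtained the ratio $O(k/\log k)$. Dynia, Łopuszański and Schindelhauer [11] proved a lower bound of $\Omega(\log k/\log\log k)$. The upper bound was improved by Cosson [5], and then by Cosson and Massoulié to $O(\sqrt k)$ [7] and to $O(\log^2k)$ [8].

For **arbitrary graphs**, the best known ratio as a function of $k$ has remained the trivial $O(k)$. Multi-agent versions of depth-first search are analysed in [3, 4, 6]. Dereniowski, Disser, Kosowski, Pająk and Uznański [9] explore any graph in $O(D)$ rounds, but with $k=Dn^{1+\varepsilon}$ agents. Ortolf and Schindelhauer [14] obtain the ratio $O(\log^2 n)$ on grids with rectangular obstacles. In September 2026, Cosson and Massoulié [8] wrote that on arbitrary graphs "it is not even known whether an $o(k)$-competitive algorithm exists".

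### New results

**Theorem 1.** For every $k\ge 2$ there is a deterministic algorithm that, without knowing $n$, $m$ or $D$, explores every graph in
$$O\Big(\frac{n\log k}{k}+D\log^2k\Big)$$
rounds in the vertex model. The same holds in the edge model with $m$ in place of $n$. In both models the algorithm is $O(\log^2k)$-competitive.

Together with the lower bound of [11], this shows that the optimal ratio on arbitrary graphs is $(\log k)^{\Theta(1)}$. Returning the agents to $r$ costs at most $D$ further rounds.

We use one external result. In *asynchronous tree exploration*, $k$ agents start at the root of an unknown tree. At each step an adversary *activates* one agent, and the algorithm moves that agent along an edge. The edges at a node are revealed when an agent reaches it. Say that a deterministic algorithm has *overhead* $f(k)\ge1$ if it visits all nodes within
$$2N+k f(k)H$$
activations, for every tree with $N$ nodes and depth at most $H$ and every activation sequence.

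**Theorem A** (Cosson and Massoulié [8, Theorem 1]). There is an asynchronous tree exploration algorithm with overhead $O(\log^2k)$.

Theorem 1 follows from Theorem A and the following reduction, which we prove in full.

**Theorem 2.** Suppose an asynchronous tree exploration algorithm $\mathcal A$ has overhead $f(k)$. Then arbitrary graphs can be explored deterministically in $O(n\log k/k+f(k)D)$ rounds in the vertex model, and in $O(m\log k/k+f(k)D)$ rounds in the edge model.

The earlier overhead $O(k)$ from [7] is already enough to answer the $o(k)$ question. Applying Theorem 2 with about $\sqrt{k\log k}$ of the agents then gives the ratio $O(\sqrt{k\log k})$.

### Approach

One cannot simply run a tree algorithm on the spanning tree that the search produces, because that tree can be much deeper than $D$.

We start from the algorithm *Divide & Explore* of Bampas et al. [2], which maximizes the number of tree nodes visited by agents with limited energy. It keeps the remaining work as a family of edge-disjoint subtrees. It moves the root of a subtree down while only one branch is unfinished. It splits a subtree only when both sides are deep, so that the edges of the two sides pay for the travel the split causes.

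We apply this idea to the spanning tree, and call the subtrees *jobs*. Each job is explored in an order that keeps its branches comparably deep. Any idle agent near a job may then split it at any time, and all travel on jobs costs $O(n)$ in total (Section 2).

It remains to bring idle agents near jobs. For this we build a second tree online, the *guide tree*, and let the idle agents explore it using $\mathcal A$ (Sections 3 and 4). An agent that is busy with a job is simply not activated. We show that depth $O(D)$ suffices for the guide tree to outlast the exploration of $G$ (Section 5), and that it has only $O(n\log k)$ nodes (Section 6).

Three other ingredients have precedents. Duncan, Kobourov and Kumar [10] maintain subtrees of a spanning tree to explore a graph with one tethered robot. Keeping only the shallowest route to a destination is how layered graphs are reduced to trees in [12]. Our use of one clock per distance scale is inspired by network synchronizers [1].

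Until the last paragraph of Section 7 we work in the vertex model. Logarithms are to base 2.

## 2. Jobs

### The search tree

The algorithm *processes* each vertex once, while an agent stands on it. It ignores the neighbour lists of unprocessed vertices. A vertex is *discovered* if it is $r$ or a neighbour of a processed vertex. The *frontier* is the set of discovered, unprocessed vertices. The *known graph* consists of the discovered vertices and all edges with a processed endpoint.

"Time $t$" means the end of round $t$. Let $F_t$ be the frontier at time $t$, and let $d_t$ be distance in the known graph at time $t$. Thus $F_0=\{r\}$. Distances never increase with time, a fact we use without comment.

When a vertex is processed, the neighbours that it newly discovers become its children in the *search tree*. Let $h(a)\ge1$ be the number of vertices on a longest downward path from $a$ in the current search tree. The *rank* of $a$ is $\lfloor\log h(a)\rfloor$. A vertex is *live* if its subtree contains a frontier vertex, and *dead* otherwise. Dead vertices stay dead.

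### Jobs and targets

A *job* $J$ is a set of live siblings in the search tree, called its *tops*. Its frontier $F(J)$ consists of the frontier vertices in the subtrees of its tops. Initially the only job is $\{r\}$. The frontiers of the jobs will always partition the frontier.

After every change, a job is *normalized*. Dead tops are deleted. Then, while the job has exactly one top and that top is processed, the top is replaced by its live children. A job without tops is finished and disappears. Every other job has one of two forms, for which we define a *base* $b(J)$ and a *size* $s(J)$.

* An *atomic* job is a single frontier vertex $x$. Put $b(J)=x$ and $s(J)=0$.
* A *non-atomic* job has at least two tops. Its base is their common parent, and $s(J)$ is the largest $h(a)$ over its tops $a$.

In both cases,
$$\text{every vertex of }F(J)\text{ is within distance }s(J)\text{ of }b(J).\tag{1}$$

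The *target* of a job is found as follows. Choose the top of least rank, then repeatedly the live child of least rank, until a frontier vertex is reached. Break ties by identifier.

To *split* a non-atomic job, remove one top whose subtree does not contain the target, make that top a new job, and normalize both jobs. The old job keeps its identity and its target.

A discovered vertex $v$ is *rich* at time $t$ if
$$d_t(v,b(J))\le49\,s(J)$$
for some job $J$. Otherwise it is *poor*. By (1), every frontier vertex is rich.

### A round

Each job has its own agent, called its *worker*. When the job finishes, the worker becomes *returning* and retraces the moves it made for that job. It then becomes *free*. Initially one agent is the worker of $\{r\}$ and the others are free.

Round $t$ has four steps.

1. **Move.** Each worker not on its target takes one step towards it along a shortest known path. Each returning agent retraces one move. Free agents move as described in Section 4.
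2. **Process.** Among the targets of time $t-1$, process those on which any agent now stands, one after another. Normalize the jobs. Stop if the frontier is empty.
3. **Split.** While some free agent stands at a vertex $v$ with $d_t(v,b(J))\le49s(J)$ for a non-atomic job $J$, split $J$. That agent is *recruited* as the worker of the new job.
4. **Update** the guide tree as described in Section 4.

Every vertex of $F_t$ belongs to $F_{t-1}$ or is a child of a vertex of $F_{t-1}$.

An *event* of a job $J$ is one of the following.

* $J$ is atomic and its vertex is processed. This event has *size* 1.
* $J$ is non-atomic and a top dies or is split off. The size of this event is the value of $s(J)$ just before it.

Write $\sigma_e\ge1$ for the size of event $e$. Let $w_t\le k$ be the number of jobs at time $t$.

**Lemma 3.** However the free agents move,
$$\sum_e\sigma_e\le21n\qquad\text{and}\qquad\sum_{t\ge0}w_t=O(n).$$

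*Proof.* Call two live siblings *companions* if both lie in subtrees of tops of the same job. Siblings are created together, with rank 0. Jobs never merge and tops only move down, so two companions have been companions ever since their creation.

While $a$ has a companion, $h(a)$ changes only when the target of its job lies in the subtree of $a$ and is processed. At that moment $a$ has least rank among its companions, and its rank rises by at most one. Hence the ranks of companions $a,a'$ differ by at most one, and
$$h(a')<4h(a).\tag{2}$$

Let $g(a)$ be the largest value of $h(a)$ while $a$ has a companion, or 0 if it never has one. Let $h^*$ be the final value of $h$. In each family of siblings, call one with largest $h^*$ *heavy* and the others *light*. Following heavy children from a light vertex $a$ gives a path with $h^*(a)$ vertices. These paths are disjoint, so $\sum_{a\text{ light}}h^*(a)\le n$. For light $a$ we have $g(a)\le h^*(a)$. For heavy $a$ with $g(a)>0$, inequality (2) gives $g(a)\le4h^*(a')$ for some light sibling $a'$. Therefore
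$$\sum_a g(a)\le5n.\tag{3}$$

*Events.* There are at most $n$ events of atomic jobs. An event that removes a top $a$ from a non-atomic job has size at most $4g(a)$, by (2). Each vertex is removed in this way at most once. So $\sum_e\sigma_e\le n+20n$.

*Movement of targets.* Suppose a target $x$ is processed and the job's next target is $x'$. If $x'$ is a child of $x$, the target moves distance 1.

Otherwise, let $a$ and $a'$ be the children of their lowest common ancestor that lead to $x$ and $x'$. Just before the processing, $a$ and $a'$ were companions and the target rule preferred $a$. The rank of $a'$ has not changed. So $a$ has died or its rank has risen. The target moves at most $h(a)+h(a')\le5h(a)$, with heights taken before the processing.

A vertex $a$ dies once. Its rank rises only from heights of the form $2^i-1$, once from each. So the values $h(a)$ on all these occasions sum to at most $3g(a)$. By (3), targets move a total distance of at most $n+75n$.

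*Workers.* In every round, each existing job either has its target processed or has its worker come one step closer to the target. The first case occurs at most $n$ times in all. A worker recruited by a split of size $\sigma$ starts within distance $50\sigma$ of its target, by (1). Afterwards this distance grows only when the target moves. Hence
$$\sum_t w_t\le n+76n+50\cdot21n.\qquad\square$$

In particular, the frontier becomes empty in some round $T$, and all vertices have then been visited. Our task is to bound $T$. For convenience, regard the jobs and distances as constant before time 0 and after time $T$.

## 3. Grouping jobs at each scale

A *scale* is a number $\rho\in\{1,2,4,\dots\}$. Let $E_\rho(t,t']$ be the number of events of size at least $\rho/50$ in rounds $t+1,\dots,t'$. Let $E_\rho$ be the number of such events overall. By Lemma 3,
$$\sum_\rho\rho E_\rho\le100\sum_e\sigma_e=O(n).\tag{4}$$

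The frontier of a set of jobs is the union of their frontiers. Its *diameter* is the largest distance in the current known graph between two vertices of this frontier. A partition of the jobs into *classes* is *$q$-admissible* if each class is a single job or has diameter at most $q$. Let $N_t(q)$ be the least number of classes in a $q$-admissible partition at time $t$. It is nonincreasing in $q$ and at most $w_t$.

We *follow a partition at scale $\rho$* through later rounds by these rules.

* Each job stays in its class until it finishes.
* A job created by a split of size $\sigma$ joins the class of the old job if $2\sigma<\rho$. Otherwise it founds a new class.
* A class whose jobs have all finished is kept as an empty class.

**Lemma 4.** Let $q\ge\rho-1$, and follow at scale $\rho$ a partition that is $q$-admissible at time $t$. At any time $t'\ge t$, its nonempty classes form a $(q+2(t'-t))$-admissible partition, and at most $E_\rho(t,t']$ classes have been founded. In particular,
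$$N_{t'}\big(q+2(t'-t)\big)\le N_t(q)+E_\rho(t,t'].\tag{5}$$

*Proof.* A processing step adds no job to a class and increases its diameter by at most 2. A split with $2\sigma\ge\rho$ shrinks the frontier of one class and founds a single-job class. Such a split is counted by $E_\rho(t,t']$. A split with $2\sigma<\rho$ leaves the frontier of its class unchanged. If that class was a single job, its diameter is at most $2\sigma\le\rho-1\le q$, by (1). $\square$

For every scale $\rho$ and every $\tau\in\{0,\rho,2\rho,\dots\}$, the rounds $\tau+1,\dots,\tau+\rho$ form a *window* of scale $\rho$. At time $\tau$, choose a $3(\rho-1)$-admissible partition with the fewest classes. Follow it at scale $\rho$ until time $\tau+\rho$. The resulting classes are the *classes of the window*. Classes of different windows are regarded as different objects.

By Lemma 4, throughout the window each nonempty class is a single job or has diameter at most $5\rho$. For $\rho=1$, every nonempty class is a single job, because the initial partition is 0-admissible and every split founds a new class.

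**Lemma 5.** Suppose that at a time $t\in[\tau,\tau+\rho]$ a class $\Gamma$ of the window contains a job $J$ with $2s(J)<\rho$. Let $z\in F(J)$ at that time. Then at every time from $t$ to $\tau+\rho$, the whole frontier of $\Gamma$ is within distance $6\rho$ of $z$.

*Proof.* At time $t$ the diameter of $\Gamma$ is at most $5\rho$, whether or not $J$ is its only job. Each later frontier vertex of $\Gamma$ descends, by at most $\rho$ generations, from a frontier vertex of $\Gamma$ at time $t$. $\square$

## 4. The guide tree

Fix an integer $H\ge1$, which will bound the depth of the guide tree $U$. We speak of *nodes* of $U$ and *vertices* of $G$.

Each node has a *location*, which is a discovered vertex. The locations of a parent and its child are equal or adjacent in the known graph. Between updates, each node is either an *open* leaf or *sealed*. A sealed node never receives further children. An open leaf is either *parked* or *waiting*. Initially $U$ consists of a sealed root with one parked child, both located at $r$.

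### Moving the free agents

We run $\mathcal A$ on $U$ with one virtual copy of each agent, and we choose the activations. A free agent always stands at the location of its copy. It is *blocked* if the node of its copy has an open child.

In step 1 of a round, we activate the copy of each free, unblocked agent once. The agent moves to its copy's new location. Copies of workers and returning agents are not activated. Thus a returning agent ends at the location of its copy. If $\mathcal A$ has finished, free agents stay put.

A copy only ever enters sealed nodes. So everything that $\mathcal A$ sees is consistent with every later state of $U$.

### Updating the tree

A parked leaf stays parked as long as its location is rich. When its location becomes poor, it asks to be continued towards all parts of the frontier. Requests for the same class are pooled, and only a shallowest requester is continued there.

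Formally, open leaves *request* classes of windows. A requested class is called a *stop*, and its scale is that of its window. From its first request until it is served, a stop has one *holder*, which is a waiting leaf. A leaf may hold several stops. A stop of the window $\tau+1,\dots,\tau+\rho$ is *due* in the round in which it becomes empty, if that happens within the window. Otherwise it is due in round $\tau+\rho+1$.

The update in a round $t<T$ has four parts.

* **Serve.** For each stop due in round $t$, choose a vertex $x$ of its frontier at time $t-1$. Attach to its holder a path whose locations follow a shortest known path to $x$, followed by two more nodes located at $x$. The last node is parked and the other new nodes are sealed. The stop is no longer held.
* **Wait.** Each node that was a waiting leaf at time $t-1$ receives one further child at its own location, and is sealed. This child is waiting and takes over its parent's unserved stops.
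* **Wake.** Each parked leaf $u$ whose location $v$ is poor at time $t$ *wakes*, that is, becomes waiting. This includes leaves that have just been created. For every $y\in F_t$, let $\rho$ be the least scale with $d_t(v,y)\le24\rho$. If
$$\operatorname{depth}(u)+33\rho\le H,$$
then $u$ requests, *on account of $y$*, the class whose frontier contains $y$ in the window of scale $\rho$ that contains round $t$. The holder of each requested stop becomes a shallowest leaf among its new requesters and its current holder, if any.
* **Discard.** Each waiting leaf that holds no stop is sealed.

By construction, each node has at most one open child, and that child has the same location as the node.

**Lemma 6.** Suppose a leaf $u$ located at $v$ requests a stop $\Gamma$ of scale $\rho$ in round $t$, on account of $y$. Put $\delta=d_t(v,y)$.

1. We have $\rho\le\delta$. If $\rho\ge2$, then $\delta>12\rho$.
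2. From time $t$ to the end of the window, the frontier of $\Gamma$ is within distance $6\rho$ of $y$.
3. Serving $\Gamma$ adds at most $32\rho$ nodes. The new parked leaf is located within distance $\delta/2$ of $y$, and its depth is at most $\operatorname{depth}(u)+33\rho$.

*Proof.* Let $J$ be the job with $y\in F(J)$ at time $t$. Since $v$ is poor,
$$49s(J)<d_t(v,b(J))\le\delta+s(J).$$
So $48s(J)<\delta\le24\rho$. This gives $\delta\ge1$ and $2s(J)<\rho$. Part 1 now follows from the minimality of $\rho$, and part 2 from Lemma 5.

Let $x$ be the vertex chosen when $\Gamma$ is served. If $\rho\ge2$, then $x$ is within distance $6\rho<\delta/2$ of $y$. If $\rho=1$, then $J$ is atomic and is the only job of $\Gamma$. The stop is then served in round $t+1$, with $x=y$.

The final holder has the location of some requester of $\Gamma$. By part 2, applied to that request, this location is within distance $24\rho+6\rho$ of $x$. So at most $30\rho+2\le32\rho$ nodes are added.

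At time $t$ the holder has depth at most $\operatorname{depth}(u)$. The holder's depth grows by at most one per round, and the stop is held at no more than $\rho$ times. So every holder from time $t$ on has depth at most $\operatorname{depth}(u)+\rho-1$. The depth bound follows. $\square$

Let $W$ be the sum of the scales of all stops.

**Lemma 7.** The tree $U$ always has depth at most $H$ and at most $2+33W$ nodes.

*Proof.* Charge each node created in Wait to a stop that its parent held at time $t-1$. A stop of scale $\rho$ is charged at most $\rho$ times, and serving it adds at most $32\rho$ nodes. By Lemma 6 and its proof, all these nodes have depth at most $\operatorname{depth}(u)+33\rho\le H$, where $u$ is a first requester of the stop. $\square$

## 5. Depth $O(D)$ suffices

**Lemma 8.** If $H\ge67D$, then $U$ has an open leaf at every time $0\le t<T$.

*Proof.* Fix a shortest path $r=p_0,p_1,\dots$ in $G$ to a vertex that is processed in round $T$. For $t<T$, let $i(t)$ be the least index for which $p_{i(t)}$ is unprocessed at time $t$, and put $y_t=p_{i(t)}$. Then $y_t\in F_t$, and $i(t)$ is nondecreasing and at most $D$. The path up to $y_t$ is in the known graph at time $t$. Hence
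$$d_{t'}(y_t,y_{t'})\le i(t')-i(t)\qquad(t\le t'<T).\tag{6}$$

We construct a sequence of parked leaves $u_0,u_1,\dots$, beginning with the initial one. Suppose $u_j$ wakes in round $t_j<T$. Let $\delta_j$ be the distance at time $t_j$ from its location to $y_{t_j}$. We show by induction that the depth limit permits $u_j$ to make its request on account of $y_{t_j}$. We then let $u_{j+1}$ be the leaf created when that stop is served. This happens after round $t_j$, if it happens at all.

We have $\delta_0\le i(t_0)$. For $l<j$, Lemma 6(3) and (6) give
$$\delta_{l+1}\le\tfrac12\delta_l+i(t_{l+1})-i(t_l).$$
Summing these inequalities yields $\sum_{l\le j}\delta_l\le2i(t_j)\le2D$.

Let $\rho_l$ be the least scale with $\delta_l\le24\rho_l$. A poor vertex is not in the frontier, so $\delta_l\ge1$ and $\rho_l\le\delta_l$. By Lemma 6(3),
$$\operatorname{depth}(u_j)+33\rho_j\le1+33\sum_{l\le j}\rho_l\le1+66D\le H.$$
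So the request is permitted, which completes the induction.

At every time $t<T$, therefore, either some $u_j$ is parked or a stop requested by some $u_j$ is held by a waiting leaf. $\square$

## 6. The guide tree is small

A bound of $O(n)$ for each scale separately would lose a factor $\log n$, which is not bounded in terms of $k$. Instead, we charge the stops of scale $\rho$ to the drop in $N_t(q)$ between $q\approx\rho$ and $q\approx k\rho$. These drops telescope over the scales.

**Lemma 9.** $W=O(n\log k)$.

*Proof.* **Step 1: every wake-up has a cause.** Suppose a leaf located at $v$ wakes in round $t$. Then $v$ was rich at time $t-1$. Indeed, either the leaf was parked at time $t-1$, or it has just been created at a vertex of $F_{t-1}$. So at time $t-1$ some job $J$ satisfied $d_{t-1}(v,b(J))\le49s(J)$.

If $J$ had no event in round $t$, it would keep its base and its size would not decrease. Then $v$ would still be rich. So $J$ has an event in round $t$. Call the first such event $e$ the *cause* of the wake-up. Its size $\sigma_e$ is at least the size of $J$ at time $t-1$.

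Fix a vertex $z_e$ in the frontier of $J$ at time $t-1$, depending only on $e$. By (1),
$$d_t(v,z_e)\le50\sigma_e.\tag{7}$$

For each stop, fix one of its requests. This assigns to the stop a round $t$, vertices $v$ and $y$, and a cause $e$.

**Step 2: very large causes.** Call a stop of scale $\rho$ *cheap* if $\sigma_e>k\rho$. For given $e$ and $\rho$, at most $k$ stops of scale $\rho$ have cause $e$. This is because they are classes of one window, all nonempty at the end of the round of $e$. Hence the cheap stops contribute at most
$$\sum_e\ \sum_{\rho<\sigma_e/k}k\rho\le2\sum_e\sigma_e=O(n)$$
to $W$.

**Step 3: the other stops of one window.** Fix a window of scale $\rho$ that starts after time $\tau$. Let $S_{\rho,\tau}$ be the number of its stops that are not cheap. Let $M$ be the total number of its classes, including empty ones, and put
$$\Delta_{\rho,\tau}=M-N_{\tau+\rho}(356k\rho).$$
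We claim that
$$S_{\rho,\tau}\le2\Delta_{\rho,\tau}+E_\rho(\tau,\tau+\rho].\tag{8}$$

In this step, frontiers and distances are taken at time $\tau+\rho$ unless stated otherwise. The distance between two nonempty classes is the least distance between their frontiers.

Let $Z$ be the set of empty classes. Let $X$ be the set of nonempty classes of diameter at most $12\rho$. Every stop lies in $X\cup Z$, by Lemma 6(2). Every class outside $X\cup Z$ is a single job.

Choose a maximal set $Y\subseteq X$ of classes with pairwise distances greater than $160k\rho$. Merge each class of $X\setminus Y$ into a class of $Y$ within distance $160k\rho$, and delete the empty classes. Each merged class has diameter at most $3\cdot12\rho+2\cdot160k\rho\le356k\rho$. The result is a $356k\rho$-admissible partition, so
$$|Z|+|X\setminus Y|\le\Delta_{\rho,\tau}.\tag{9}$$
In particular, at most $\Delta_{\rho,\tau}$ stops lie outside $Y$.

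Now let $\Gamma\in Y$ be a stop that is not cheap, with data $t,v,y,e$. By Lemma 6(2) and (7), its whole frontier is within distance
$$6\rho+24\rho+50\sigma_e\le80k\rho\tag{10}$$
of $z_e$. Distinct such stops therefore have distinct causes. So at most $E_\rho(\tau,\tau+\rho]$ of them have $\sigma_e\ge\rho/50$.

Suppose instead that $\sigma_e<\rho/50$. Let $\Gamma'$ be the class that contains the job of $e$ at time $t-1$. This is defined because $t-1\ge\tau$. By Lemma 5, the frontier of $\Gamma'$ stays within distance $6\rho$ of $z_e$ from time $t-1$ to the end of the window. In particular, $\Gamma'\in X\cup Z$. We make three observations.

* *$\Gamma'\ne\Gamma$.* Since $\rho>50$, Lemma 6(1) gives $d_t(v,y)>12\rho$. By (7), $d_t(y,z_e)>11\rho$. So at time $t$ the vertex $y$ is in the frontier of $\Gamma$ but not in that of $\Gamma'$.
* *$\Gamma'\notin Y$.* The left side of (10) is now less than $31\rho$. So $\Gamma'$ is empty or within distance $37\rho$ of $\Gamma$.
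* *The map $\Gamma\mapsto\Gamma'$ is injective.* Suppose two such stops, with causes $e$ and $e'$, give the same $\Gamma'$. Lemma 5, applied to the earlier cause, shows that $z_e$ and $z_{e'}$ are within distance $6\rho$. The two stops are then within distance $68\rho$. As both lie in $Y$, they are equal.

Thus these stops inject into $Z\cup(X\setminus Y)$. By (9), there are at most $\Delta_{\rho,\tau}$ of them. This proves (8).

**Step 4: summing over windows.** Lemma 4 gives
$$M\le N_\tau(3(\rho-1))+E_\rho(\tau,\tau+\rho].$$
Write $\nu_t(\rho)=N_t(\rho-1)$, and let $\Lambda$ be the least power of two greater than $358k$. For each of the $\rho$ integers $t\in(\tau-\rho,\tau]$, inequality (5) and monotonicity in $q$ give
$$N_\tau(3(\rho-1))\le\nu_t(\rho)+E_\rho(t,\tau],$$
$$\nu_{t+2\rho}(\Lambda\rho)\le N_{\tau+\rho}(356k\rho)+E_\rho(\tau+\rho,t+2\rho].$$
The three time intervals above are disjoint, so
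$$\Delta_{\rho,\tau}\le\nu_t(\rho)-\nu_{t+2\rho}(\Lambda\rho)+E_\rho(\tau-\rho,\tau+2\rho].$$
Sum over these $t$ and over all $\tau\in\{0,\rho,2\rho,\dots\}$. Only finitely many terms are nonzero, and we obtain
$$\sum_\tau\rho\Delta_{\rho,\tau}\le\sum_{t>-\rho}\nu_t(\rho)-\sum_{t>\rho}\nu_t(\Lambda\rho)+3\rho E_\rho.$$

For $t\le\rho$ the entire frontier has diameter at most $2\rho$, so $\nu_t(\Lambda\rho)\le1$. For $t<0$ we have $\nu_t(\rho)=\nu_t(\Lambda\rho)=1$. Hence
$$\sum_\tau\rho\Delta_{\rho,\tau}\le\sum_{t\ge0}\big(\nu_t(\rho)-\nu_t(\Lambda\rho)\big)+2\rho+3\rho E_\rho.\tag{11}$$

**Step 5: summing over scales.** By Lemma 6(1), every stop has scale at most $n$. For fixed $t$, telescoping and $0\le\nu_t\le w_t$ give
$$\sum_{\rho\le n}\big(\nu_t(\rho)-\nu_t(\Lambda\rho)\big)\le w_t\log\Lambda.$$
Combining this with (8) and (11),
$$\sum_{\rho\le n}\sum_\tau\rho S_{\rho,\tau}\le2\log\Lambda\sum_{t\ge0}w_t+8n+7\sum_\rho\rho E_\rho.$$
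By Lemma 3 and (4), the right side is $O(n\log k)$. Adding the cheap stops completes the proof. $\square$

## 7. Proof of Theorem 2

**Running time when $H\ge67D$.** We count the $kT$ pairs (agent, round) according to the agent's status at the start of the round.

Workers account for $\sum_t w_t=O(n)$ pairs. Returning agents account for at most as many.

Suppose an agent is free at the start of a round $t\le T-3$. We claim that it is activated or recruited in one of the rounds $t,\dots,t+3$. Assume not. Then it stays free at a vertex $v$, and its copy stays at a node $p$. At the start of round $t$, the node $p$ has a unique open child $u$, which is located at $v$.

The agent is not recruited in round $t$. So at time $t$, either $v$ is poor or $\{v\}$ is an atomic job. In the second case $v$ is processed in round $t+1$, because the agent stands on it. Since the agent is again not recruited, $v$ is then poor at time $t+1$.

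In either case $u$ is no longer parked at time $t+1$, and so it is sealed by time $t+2$. The sealed node $p$ gains no children. The agent is therefore unblocked in round $t+3$. By Lemma 8, $\mathcal A$ has not finished, so the agent is activated. This contradiction proves the claim.

Let $Q$ be the total number of activations. Each recruitment is an event, so there are at most $21n$ recruitments. By the claim, free agents account for at most $4(Q+21n)+3k$ pairs.

All $Q$ activations form a valid execution of $\mathcal A$ on the fixed tree $U$ as it stands at time $T-1$. By Lemma 8, this tree has an open leaf, and no copy has visited that leaf. The guarantee of $\mathcal A$, with Lemmas 7 and 9, gives
$$Q\le2(2+33W)+kf(k)H=O\big(n\log k+kf(k)H\big).$$
Adding the three counts and dividing by $k$, we obtain
$$T\le c\Big(\frac{n\log k}{k}+f(k)H\Big)\tag{12}$$
for an absolute constant $c$.

**Unknown $D$.** The algorithm is well defined for every $H\ge1$. For $H=1,2,4,\dots$, run it from scratch for at most $\lceil2cf(k)H\rceil$ rounds. If it has not finished, all agents retrace their moves to $r$, and the next attempt begins.

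By (12), an attempt succeeds as soon as
$$H\ge\max\Big\{67D,\ \frac{n\log k}{kf(k)}\Big\}.$$
The time limits grow geometrically, so the total time is $O(n\log k/k+f(k)D)$. This proves Theorem 2 in the vertex model.

**The edge model.** Form a graph $G'$ as follows. Replace each edge that joins port $i$ of $v$ to port $j$ of $u$ by the path
$$v,\ (v,i),\ (u,j),\ u.$$
The graph $G'$ has $n+2m\le3m+1$ vertices, all within distance $3D+1$ of $r$. We simulate the vertex-model algorithm on $G'$.

An agent simulated at $v$ or at $(v,i)$ physically stands at $v$. It knows the neighbours of $v$ in $G'$, since they correspond to the ports of $v$. To move from $v$ to $(v,i)$, it crosses port $i$ and comes back, which reveals the neighbour $(u,j)$. To move from $(v,i)$ to $(u,j)$, it crosses the edge once. To move from $(v,i)$ to $v$, it stays put.

Each simulated round takes at most two real rounds. Once all vertices of $G'$ have been visited, all edges of $G$ have been traversed. The running time is $O(m\log k/k+f(k)D)$. This proves Theorem 2, and with Theorem A it proves Theorem 1. $\blacksquare$

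## 8. Remaining questions

The exact competitive ratio lies between $\Omega(\log k/\log\log k)$ and $O(\log^2k)$. This gap is now the same for arbitrary graphs as for trees. We do not know whether the factor $\log k$ in the first term of Theorem 1 can be removed. Our algorithm also relies on unrestricted communication, and it does not address the model in which agents communicate only through whiteboards at the vertices.
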